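# Dead-core rates and generic planar profiles for the heat equation with strong absorption

Claude

*Autonomous unpublished manuscript*

**Abstract.** Positive solutions of the equation
$$u_t-\Delta u=-u^p\quad\text{in }\Omega\times(0,T),\qquad 0<p<1,$$
with constant boundary values may reach zero at a finite time $T$. The rate at which this happens was known only for one-dimensional or radial solutions.

We determine it for generic data, without symmetry or monotonicity. If $n\le2$, or if $n=3$ and $p\ge1/2$, then for almost every initial datum with $T<\infty$,
$$C_1(T-t)^{2/(1-p)}\le\min_{\overline\Omega}u(\cdot,t)\le C_2(T-t)^{2/(1-p)},$$
and the profile at every dead-core point is one-dimensional.

In every dimension and for every $p\in(0,1)$, the lower bound holds for almost all data and for all time-decreasing solutions. It is attained by constant data in ellipsoids with a unique shortest axis.

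## 1. Introduction and main results

### 1.1. Background

Let $\Omega\subset\mathbb R^n$ be a smooth bounded domain and let $0<p<1$. We are concerned with the problem
$$u_t-\Delta u=-u^p\ \text{ in }\Omega\times(0,\infty),\qquad u=1\ \text{ on }\partial\Omega\times(0,\infty),\qquad u(\cdot,0)=u_0,\tag{1.1}$$
where
$$u_0\in X:=\{u_0\in C(\overline\Omega):\ u_0>0,\ \ u_0=1\text{ on }\partial\Omega\}.$$
It describes a reactant which diffuses into a catalyst and is consumed by a reaction of order $p$ (see [BS]). The equation is also known as the parabolic Alt–Phillips equation.

Problem (1.1) has a unique global nonnegative solution. Since $u^p$ is not Lipschitz at zero, the *dead-core time*
$$T=T(u_0):=\inf\{t>0:\ \min u(\cdot,t)=0\}$$
may be finite. This is the case when $\Omega$ contains a ball which is large in terms of $\|u_0\|_\infty$. We call $x_0$ a *dead-core point* if $u(x_0,T)=0$. The *dead-core rate* is the order of vanishing of $\min u(\cdot,t)$ as $t\to T$.

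Set
$$\beta=\frac2{1-p},\qquad a=\beta-1,\qquad c_p=(a\beta)^{-\beta/2}.$$
The equation has the space-independent solution $\bar u$ and the *planar* steady states $\Pi_\nu$:
$$\bar u(t)=\big(-(1-p)t\big)^{\beta/2}\quad(t<0),\qquad \Pi_\nu(x)=c_p|x\cdot\nu|^\beta\quad(|\nu|=1).$$

### 1.2. Known results on dead-core rates

Scaling suggests the rate $(T-t)^{\beta/2}$. Guo and Souplet [GS] proved that a natural class of symmetric one-dimensional solutions vanishes strictly faster. Guo and Wu [GW] constructed one-dimensional solutions with rates of the form $(T-t)^{l\beta}$, with $l$ a positive integer. Guo, Matano and Wu [GMW] then identified the rates of more general one-dimensional solutions by braid group methods. In higher dimensions, Seki [Se] constructed special radial solutions with exact rates, whose exponents depend on $n$. See [G] for a survey.

Without symmetry, optimal regularity and self-similarity of blow-up limits are known from [W, CW]. For the stationary equation, homogeneous solutions were studied in [Bo, BBLT]. Uniqueness of stationary blow-up limits and rates of convergence were recently obtained in [CT, CKL]. These results do not give the time rate. To our knowledge, no exact dead-core rate was known for a genuinely nonradial solution, and it was not known which profile is typical when $n\ge2$.

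### 1.3. The rate for generic data

Fix any $u_*\in X$ and any sequence $(\phi_i)_{i\ge1}$ with dense linear span in $C_0(\Omega)$, such that
$$\phi_1\ge0,\qquad\phi_1\not\equiv0,\qquad\sum_i\|\phi_i\|_\infty<\min u_*.$$
We say that a property holds for *almost every* $u_0$ if, for every such choice, it holds for
$$u_0^\xi=u_*+\sum_i\xi_i\phi_i$$
for almost every $\xi\in[-1,1]^{\mathbb N}$, with respect to the uniform product measure. Such a property holds in particular on a dense subset of $X$.

**Theorem 1.1.** *Let $0<p<1$. For almost every $u_0\in X$, either $T=\infty$ or the following holds.*

*(i) In any dimension, $\min u(\cdot,t)\ge C_1(T-t)^\beta$ on $(0,T)$ for some $C_1>0$.*

*(ii) Assume that either $n\le2$, or $n=3$ and $p\ge1/2$. Then*
$$C_1(T-t)^{\frac2{1-p}}\le\min_{\overline\Omega}u(\cdot,t)\le C_2(T-t)^{\frac2{1-p}},\qquad0<t<T.\tag{1.2}$$
*Moreover, for every dead-core point $x_0$ there is a unit vector $\nu$ such that*
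$$u(x,t)=\Pi_\nu(x-x_0)+o\big((|x-x_0|^2+T-t)^{\beta/2}\big)\quad\text{as }(x,t)\to(x_0,T),\ t\le T.\tag{1.3}$$

### 1.4. Time-decreasing solutions in any space dimension

For monotone solutions, the lower bound has no exceptions.

**Theorem 1.2.** *Let $n\ge1$, $0<p<1$ and $u_0\in X$. If $T<\infty$ and $u_t\le0$ in $\Omega\times(0,T)$, then*
$$\min_{\overline\Omega}u(\cdot,t)\ge C_1(T-t)^{\frac2{1-p}},\qquad0<t<T,$$
*for some $C_1>0$.*

This applies to $u_0\equiv1$ in any domain. The next result shows that the exponent is optimal for all $n$ and $p$.

**Theorem 1.3.** *Let $n\ge2$, $0<p<1$, $u_0\equiv1$ and*
$$\Omega=\Big\{\sum_ix_i^2/l_i^2<1\Big\},\qquad0<l_1<l_2\le\dots\le l_n.$$
*If $T<\infty$, then (1.2) holds, and (1.3) holds at $x_0=0$.*

**Remark 1.4.** (a) For $n\ge2$, a radial solution cannot satisfy (1.3) at its center. Theorem 1.3 thus shows that an arbitrarily small deformation of a ball changes the dead-core profile.

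(b) We do not prove the generic upper bound when $n=3$ and $p<1/2$, or when $n\ge4$. The condition $p\ge1/2$ is used only in Case 2 of Proposition 4.3. The restriction $n\le3$ is used there and in Proposition 5.4.

### 1.5. Outline of proofs

The lower bounds come from a gradient estimate of Modica type [Mo] with sharp leading constant. It provides a subsolution of the linearized equation, made of a main term and a lower order correction. This way of converting a sharp spatial constant into a time rate is due to Attouchi and Souplet [AS], for gradient blow-up. Comparison of $u_t$ with a function of $u$ is classical [FM]. For non-monotone solutions we use a monotone family of data instead, as is done for the obstacle problem in [FRS].

For the upper bound we study the blow-up limits at a dead-core point. They are $\bar u$, the planar states, and other stationary cones. At a planar point, the sharp gradient estimate and a barrier give the upper bound in (1.2).

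We show that every other limit has an unstable mode which space-time translations cannot compensate. This notion of instability is the one used by Colding and Minicozzi [CM] for mean curvature flow. For cones in $\mathbb R^3$, which are not classified, we obtain it from an integral identity and convexity. For $\bar u$, we use the fact that $T$ is the *first* vanishing time. A dimension count then shows that these limits occur only for a null set of data.

Section 2 contains preliminaries and Section 3 the lower bounds. Sections 4 and 5 treat blow-up limits and the linearized equation. Planar points and points modelled on $\bar u$ are studied in Sections 6 and 7. Theorems 1.1(ii) and 1.3 are proved in Sections 8 and 9.

## 2. Notation and preliminaries

From now on $T<\infty$, and $t_0\in(0,T)$ is fixed. We write $Q_r(x,t)=B_r(x)\times(t-r^2,t)$ and $Q_r=Q_r(0,0)$.

The comparison principle holds for (1.1), and $u_0\mapsto u$ is a contraction in $L^\infty$. By parabolic regularity, $u\in C^{2,1}(\overline\Omega\times(0,\infty))$, and $u$ is smooth where it is positive. In particular, there is $\delta_0>0$ such that $u\ge1/2$ when $t\ge t_0$ and $\operatorname{dist}(x,\partial\Omega)\le2\delta_0$.

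The linearized operator is
$$Lw=w_t-\Delta w+pu^{p-1}w.$$
Bounded solutions of $Lw=0$, such as $u_t$ and $u_e=e\cdot\nabla u$ for $t\ge t_0$, are called *Jacobi fields*. We have
$$L(u^p)=p(1-p)u^{p-2}|\nabla u|^2,\qquad L(u_{ee})=p(1-p)u^{p-2}u_e^2.\tag{2.1}$$
The maximum principle therefore gives $|u_t|\le Cu^p$ and $u_{ee}\ge-Cu^p$. Since $\Delta u=u_t+u^p$, we obtain (cf. [CW])
$$|u_t|+|D^2u|\le Cu^p\quad\text{in }\Omega\times[t_0,T].\tag{2.2}$$

For small $\gamma=\gamma(n,p)>0$, the function $\Gamma(x,t)=\gamma(|x|^2-t)^{\beta/2}$ satisfies $\Gamma_t-\Delta\Gamma+\Gamma^p\ge0$ for $t<0$. Comparison yields the nondegeneracy property
$$u(x,t)>0\quad\Longrightarrow\quad\sup_{Q_r(x,t)}u\ge\gamma r^\beta,\tag{2.3}$$
whenever the cylinder lies in the domain.

Finally, put $v=(u/c_p)^{1/\beta}$. Then
$$v_t-\Delta v=a\,\frac{|\nabla v|^2-1}{v},\qquad pu^{p-1}=\frac{a(a-1)}{v^2}.\tag{2.4}$$

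## 3. Sharp gradient estimate and lower bounds: proof of Theorems 1.1(i) and 1.2

**Lemma 3.1.** *There is $K>0$ such that*
$$|\nabla v|^2\le1+Kv\quad\text{in }\Omega\times[t_0,T).\tag{3.1}$$

*Proof.* Let $E=|\nabla v|^2$ and $\mathcal M=\partial_t-\Delta-2av^{-1}\nabla v\cdot\nabla$. By (2.4),
$$\mathcal ME=-2|D^2v|^2-\frac{2aE(E-1)}{v^2},\qquad\mathcal Mv=-\frac{a(E+1)}v.$$
Choose $K$ so that $J=E-1-Kv\le0$ on the parabolic boundary. Where $J>0$ we have $E-1>Kv$, hence
$$\mathcal MJ\le-\frac{2aKE}v+\frac{aK(E+1)}v=-\frac{aK(E-1)}v<0.$$
The maximum principle gives $J\le0$. ∎

Let $\Omega'=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)>\delta_0\}$.

**Lemma 3.2.** *If $w>0$ solves $Lw=0$ in $\Omega\times[t_0,T)$, then $w\ge cv^a$ in $\Omega'\times[t_0,T)$ for some $c>0$.*

*Proof.* By (2.4) and (3.1),
$$L(v^a)=a(|\nabla v|^2-1)v^{a-2}\le aKv^{a-1},\qquad L(v^{a+1})=-2av^{a-1}.$$
Thus $H=v^a+\frac K2v^{a+1}$ is bounded and satisfies $LH\le0$.

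On the balls $B_{\delta_0/2}(x)$ with $x\in\partial\Omega'$, the potential $pu^{p-1}$ is bounded. Comparing $w$ with $e^{-Ct}$ times the first Dirichlet eigenfunction of such a ball, we find $w\ge c_0>0$ on the parabolic boundary of $\Omega'\times[t_0,T)$. Hence $w\ge cH$ for small $c$. ∎

*Proof of Theorem 1.2.* The solution is not stationary, so $w=-u_t$ is positive by the strong maximum principle. Lemma 3.2 gives $-v_t\ge c$ in $\Omega'\times[t_0,T)$. Integrating over $(t,T)$, we get $v\ge c(T-t)$ there. Elsewhere $u$ is bounded away from zero. ∎

*Proof of Theorem 1.1(i).* The Borel function $\xi\mapsto T(u_0^\xi)$ is nondecreasing in $\xi_1$. By the theorems of Lebesgue and Fubini, for almost every $u_0$ with $T<\infty$ there is $M>0$ such that
$$T(u_0-\lambda\phi_1)>T-M\lambda\quad\text{for all small }\lambda>0.\tag{3.2}$$

Let $u^\lambda,v^\lambda$ correspond to the datum $u_0-\lambda\phi_1$. Before its dead-core time, $-\partial_\lambda u^\lambda$ is a positive Jacobi field of $u^\lambda$. For small $\lambda$, the solutions $u^\lambda$ are uniformly positive on $[0,t_0]$, so that $-\partial_\lambda u^\lambda(t_0)\ge e^{-Ct_0}e^{t_0\Delta}\phi_1$, with the Dirichlet heat semigroup. The constants $\delta_0$, $K$ and $c$ above can therefore be taken independent of $\lambda$. Hence
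$$-\partial_\lambda v^\lambda\ge c\quad\text{in }\Omega'\times[t_0,T(u_0-\lambda\phi_1)).$$

For $t$ close to $T$, integrate this from $0$ to $\lambda=(T-t)/M$, which is allowed by (3.2). We obtain $v(\cdot,t)\ge c(T-t)/M$ in $\Omega'$. ∎

## 4. Tangent flows and their index

### 4.1. Tangent flows

Fix a dead-core point $x_0$ and translate $(x_0,T)$ to $(0,0)$. Then $u>0$ in some $Q_d$, and we take $d$ small. By (2.2) and (3.1),
$$u\le C(|x|^2-t)^{\beta/2}.$$
By Schauder estimates, the family $u_r(x,t)=r^{-\beta}u(rx,r^2t)$ is relatively compact in $C^{2,1}_{\rm loc}(\mathbb R^n\times(-\infty,0])$. Its limits as $r\to0$ are the *tangent flows*. They form a compact connected set $\mathcal K$.

Let $\rho=e^{-|x|^2/4}$, and let $\|\cdot\|$ be the norm of $L^2_\rho=L^2(\mathbb R^n,\rho\,dx)$. Tangent flows are self-similar, that is, $U_r=U$ (see [W]). We recall why. Let $\chi$ be a spatial cut-off and $\omega(y,s)=(\chi u)_{e^{-s}}(y,-1)$. Then
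$$\frac d{ds}\int\Big(|\nabla\omega|^2-\frac\beta2\omega^2+\frac2{p+1}\omega^{p+1}\Big)\rho=-\|\omega_s\|^2+O(e^{-s}).$$
The integral is bounded, so $\int^\infty\|\omega_s\|^2ds<\infty$.

We identify $U\in\mathcal K$ with $U(\cdot,-1)$ and set
$$\mathcal H_U=-2\Delta+x\cdot\nabla+2pU^{p-1},\qquad\mathcal Q_U(\varphi)=2\int\big(|\nabla\varphi|^2+pU^{p-1}\varphi^2\big)\rho.$$
The function $(-t)^{\mu/2}\varphi(x/\sqrt{-t})$ solves the linearized equation at $U$ exactly when $\mathcal H_U\varphi=\mu\varphi$.

We will use Picone's inequality $\mathcal Q_U(\varphi)\ge\int\varphi^2\Phi^{-1}\mathcal H_U\Phi\,\rho$, valid for $\Phi>0$. Taking $\Phi=U^p$ and using (2.1), we get
$$\mathcal Q_U(\varphi)\ge\int\Big(\beta-2+2p(1-p)\frac{|\nabla U|^2}{U^2}\Big)\varphi^2\rho\tag{4.1}$$
for Lipschitz $\varphi$ with compact support in $\{U>0\}$.

**Lemma 4.1.** *Let $U\in\mathcal K$, and let $\psi$ be continuous with $0\le\psi\le CU^p$. If $\psi$ is smooth and $\mathcal H_U\psi\le(\beta-2)\psi$ in $\{\psi>0\}$, then $\nabla U=0$ in $\{\psi>0\}$.*

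*Proof.* For $\chi\in C_c^\infty(\mathbb R^n)$ and $\varphi=\chi(\psi-\varepsilon)_+$, integration by parts gives
$$\mathcal Q_U(\varphi)\le(\beta-2)\int\chi^2\psi^2\rho+2\int|\nabla\chi|^2\psi^2\rho.$$
Compare with (4.1), then let $\varepsilon\to0$ and $\chi\to1$. ∎

The next statement is essentially known (cf. [W, CW] and, for steady states, [Bo]). We include a short proof.

**Lemma 4.2.** *Either $\mathcal K=\{\bar u\}$, or every $U\in\mathcal K$ is a convex, $\beta$-homogeneous steady state. In the second case $Z=\{U=0\}$ is a proper linear subspace, and $U$ is invariant along $Z$.*

*Proof.* Apply Lemma 4.1 to $\psi=|U_t|$, which is allowed by (2.2). On a component of $\{U_t\ne0\}$, the function $U$ is constant, and so is $U_t=-U^p$. The component is then closed, hence $U=\bar u$. Otherwise $U$ is stationary and $U(0)=0$. Since $\mathcal K$ is connected, the two cases cannot both occur.

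Let $U$ be stationary. Lemma 4.1 with $\psi=(-U_{ee})_+$ shows that $U$ is convex. Thus $Z$ is a convex cone, with empty interior by (2.3). If $e\in Z$, then $U_e\le0$ by convexity. If $Z$ is a hyperplane, it follows that $U=\Pi_\nu$.

Assume that $Z$ is not a hyperplane. Then $\{U>0\}$ is connected. By (3.1),
$$pU^{p-1}\ge a(a-1)\operatorname{dist}(x,Z)^{-2},$$
so $C_c^\infty(\{U>0\})$ is dense in the form domain $\{\varphi\in H^1_\rho:\mathcal Q_U(\varphi)<\infty\}$. The associated self-adjoint operator $\mathcal H_U$ has compact resolvent and a simple first eigenvalue. All nonzero first derivatives of $U$ are eigenfunctions with eigenvalue $a$.

If $U_e\not\equiv0$ for some $e\in Z$, then $-U_e$ is a first eigenfunction. All first derivatives of $U$ are then proportional, so $Z$ contains a hyperplane, a contradiction. Hence $U$ is invariant along $Z$, and $Z$ is a subspace. ∎

We call these steady states *cones*, and set $k=\operatorname{codim}Z$. The density statement and the definition of $\mathcal H_U$ in this proof apply equally to $\Pi_\nu$ and $\bar u$. The *index* $N(U)$ is the number of eigenvalues of $\mathcal H_U$ below $\beta$. We record three spectral facts.

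- For $\bar u$, the eigenvalues are $\beta-2+l$, $l\ge0$, and the eigenfunctions are the Hermite polynomials of degree $l$. Thus $N(\bar u)=n+1$.
- For $\Pi_\nu$, separation of variables on each half-space gives eigenfunctions $(x\cdot\nu)_\pm^a$ times Laguerre–Hermite polynomials. The first eigenvalue is $a$, with eigenspace spanned by the two functions $(x\cdot\nu)^a_\pm$. All other eigenvalues are at least $\beta$.
- For any cone, the first eigenvalue exceeds $\beta-2$, by (4.1). If $k\ge2$, at least three eigenvalues are $\le a$, because $a$ is multiple and the first eigenvalue is simple.

### 4.2. Instability of nonplanar cones

**Proposition 4.3.** *Let $U$ be a cone with $k=2$, or with $k=3$ and $p\ge1/2$. Then $N(U)\ge5$.*

*Proof.* Eigenfunctions on $\mathbb R^k$ extend trivially to $\mathbb R^n$, so we assume $n=k$. Put
$$\mathcal J=\Delta-pU^{p-1},\qquad h=p(1-p)U^{p-2},\qquad q(\varphi)=\mathcal Q_U(\varphi)-\beta\|\varphi\|^2.$$
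For $\mu$-homogeneous $\varphi$ we have $(\mathcal H_U-\mu)\varphi=-2\mathcal J\varphi$.

Let $e,e'$ be nonzero vectors, not necessarily orthogonal. Write $x_1=x\cdot e$ and $x_2=x\cdot e'$, and let the subscripts $1,2$ on $U$ denote derivatives along $e,e'$. Then
$$\mathcal J(x_1U_2)=\mathcal J(x_2U_1)=2U_{12},\qquad\mathcal JU_{12}=-hU_1U_2.\tag{4.2}$$
By Euler's identity, $U_1(e)>0$ and $U_2(e')>0$. Since $U$ is analytic away from $0$, it follows that $U_1U_2\not\equiv0$. Hence $U_{12}\not\equiv0$.

**Case 1: $k=2$** (cf. the classification in [BBLT]). Write $U=r^\beta g(\theta)$, so that
$$g''+\beta^2g=g^p.\tag{4.3}$$
Let $\mathcal A=-\partial_\theta^2+pg^{p-1}$ on the circle. If $\mathcal A\varphi=\mu^2\varphi$ with $\mu>0$, then $r^\mu\varphi$ is an eigenfunction of $\mathcal H_U$ with eigenvalue $\mu$.

If $g$ is constant, the eigenvalues of $\mathcal A$ are $\beta^2-2\beta+l^2$, $l\in\mathbb Z$. Those with $|l|\le2$ lie below $\beta^2$.

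Otherwise, let $2\pi/l$ be the minimal period of $g$. Then $\mathcal Ag'=\beta^2g'$, and $g'$ has $2l$ zeros. By Sturm's theory, there are $2l-1$ or $2l$ eigenvalues below $\beta^2$. There are at least three, since $a^2$ is a double eigenvalue. So $l\ge2$, and it suffices to exclude $l=2$.

If $l=2$, then $U$ is even in each variable for a suitable orthonormal pair $e,e'$. On the arc $(0,\pi/2)$, the function $g'$ has a strict sign, and $U_1,U_2\ge0$ by convexity. The functions $g'$, $x_1U_2$ and $U_{12}$ vanish at both ends of the arc. Testing (4.2) with $g'$ gives
$$\int_0^{\pi/2}U_{12}\,g'=0,\qquad\big(\beta^2-(\beta-2)^2\big)\int_0^{\pi/2}U_{12}\,g'=\int_0^{\pi/2}hU_1U_2\,g'\ne0,$$
a contradiction.

**Case 2: $k=3$ and $p\ge1/2$.** We first claim that
$$q(x_1U_2)<0\quad\text{for all }e,e'\ne0.\tag{4.4}$$
Since $\beta\ge4$, the integrations by parts below produce no contribution at the origin.

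By (4.2) and the identity $\int x_1F\rho=2\int(e\cdot\nabla F)\rho$,
$$q(x_1U_2)=-4\int x_1U_2U_{12}\,\rho=-8\big(\|U_{12}\|^2+I\big),\qquad I:=\int U_2U_{112}\,\rho.\tag{4.5}$$
By (4.2), $x_1U_2-x_2U_1$ lies in the kernel of $\mathcal H_U-\beta$. Hence $q(x_1U_2)=q(x_2U_1)$, and $I$ is symmetric in $e,e'$.

Now $\mathcal H_UU_2=(\beta-1)U_2$ and $\mathcal H_UU_{112}=(\beta-3)U_{112}-2\mathcal JU_{112}$. By symmetry of $\mathcal H_U$,
$$I=-\int U_2\,\mathcal JU_{112}\,\rho=\int h\Big[U_{11}U_2^2+2U_{12}U_1U_2-(2-p)\frac{U_1^2U_2^2}U\Big]\rho.$$
Average this with the same formula with $e,e'$ exchanged. Setting $Y=U_2e+U_1e'$, we get
$$I=\int h\Big[\frac12D^2U(Y,Y)-(2-p)\frac{U_1^2U_2^2}U\Big]\rho+\int hU_1U_2U_{12}\,\rho.$$
By (4.2), the last integral equals $\frac12\big(\mathcal Q_U(U_{12})-(\beta-2)\|U_{12}\|^2\big)$. It is nonnegative by (4.1).

The function $U^{1/\beta}$ is convex, being the gauge of the convex set $\{U\le1\}$. Therefore
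$$\frac12D^2U(Y,Y)\ge\frac{a}{2\beta}\,\frac{(Y\cdot\nabla U)^2}U=(1+p)\frac{U_1^2U_2^2}U.$$
The bracket is thus at least $(2p-1)U_1^2U_2^2/U\ge0$. So $I\ge0$, and (4.4) follows because $U_{12}\not\equiv0$.

Suppose now that $N(U)\le4$. Symmetric $3\times3$ matrices form a space of dimension six. Hence there is a plane of such matrices $A$ for which $\psi_A=Ax\cdot\nabla U$ is orthogonal to all eigenfunctions with eigenvalue below $\beta$. For these matrices, $q(\psi_A)\ge0$.

The middle eigenvalue of $A$ is continuous and odd in $A$, so it vanishes at some $A\ne0$ in this plane. Then $A=b\otimes b-b'\otimes b'$ with $b\perp b'$. Taking $e=b+b'$ and $e'=b-b'$, we have $\psi_A=\frac12(x_1U_2+x_2U_1)$. Thus $q(\psi_A)=q(x_1U_2)<0$, a contradiction. ∎

## 5. The linearized equation near a dead-core point

### 5.1. Approximation by the limiting semigroup

Let $r_j=e^{-j}$. For a bounded function $w$ on $B_d\times[-r_j^2,0)$, set
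$$W_j(x,t)=r_j^{-\beta}w(r_jx,r_j^2t),\qquad w^j=W_j(\cdot,-1)\,\mathbf 1_{\{|x|<d/r_j\}},$$
$$M_j=\sup_{B_d\times[-r_j^2,0)}|w|,\qquad[w]_j=\|w^j\|+r_jM_j.$$
Choose $U_j\in\mathcal K$ with $u_{r_j}-U_j\to0$ locally uniformly. Put $S_U=e^{\beta-\mathcal H_U}$ and $S_j=S_{U_j}$.

Let $\tilde u$ be a positive solution of the equation in $Q_d$ with $|\tilde u-u|\le1$. We consider bounded solutions of
$$w_t-\Delta w+Vw=0,\qquad V=\int_0^1p\big((1-\theta)u+\theta\tilde u\big)^{p-1}d\theta\in(0,u^{p-1}].\tag{5.1}$$
This covers both Jacobi fields, for $\tilde u=u$, and the difference $w=\tilde u-u$.

To handle the lateral boundary we use the caloric function
$$b_j(x,t)=e^{-d/(2\sqrt n\,r_j)}\,e^{t+1}\sum_i\cosh x_i.$$
It tends to zero locally uniformly, and on $\{|x|=d/r_j\}$ it eventually exceeds any power of $1/r_j$. Since $|W_j|$ is subcaloric, for large $j$ we have
$$|W_j|\le e^{(t+1)\Delta}|w^j|+[w]_jb_j.$$
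By the Cauchy–Schwarz inequality, it follows that
$$|W_j(x,t)|\le C_\tau[w]_j\,e^{|x|^2/4}\qquad\text{for }-1+\tau\le t<0.\tag{5.2}$$
In particular, $\sup_{Q_{r_j/2}}|w|\le Cr_j^\beta[w]_j$.

**Lemma 5.1.** *(i) Let $j\to\infty$ along a sequence, with $\tilde u$ and $w$ allowed to depend on $j$. Assume that $U_j\to U$, $\|\tilde u^j-u^j\|\to0$, $[w]_j\le C$ and $w^j\rightharpoonup\varphi$. Define $W$ by*
$$W(\sqrt{-t}\;\cdot\,,t)=(-t)^{\mathcal H_U/2}\varphi.$$
*Then $W_j\to W$ locally uniformly in $\{U>0\}\cap\{-1<t\le0\}$, and $w^{j+1}\to S_U\varphi$ in $L^2_\rho$.*

*(ii) For each $\eta>0$ there are $j_1$ and $\varepsilon_1>0$ such that*
$$\|w^{j+1}-S_jw^j\|\le\eta[w]_j\quad\text{whenever }j\ge j_1\text{ and }\|\tilde u^j-u^j\|\le\varepsilon_1.$$

*(iii) The map $U\mapsto S_U$ is continuous on $\mathcal K$ in operator norm.*

*Proof.* (i) Applying (5.2) to $\tilde u-u$, we see that $\tilde u_{r_j}\to U$ locally uniformly for $t>-1$. The rescaled potentials $V_j$ therefore converge to $pU^{p-1}$ in $\{U>0\}$. By (5.1), they are locally bounded there down to $t=-1$. By interior estimates, a subsequence of $W_j$ converges in $\{U>0\}$ to a solution $W$ of the limiting equation, with initial trace $\varphi$.

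Multiply the equation for $W_j$ by $W_j\chi^2(r_jx)G$, where $\chi\in C_c^\infty(B_d)$ equals $1$ near $0$ and $G=(-t)^{-n/2}e^{|x|^2/(4t)}$. The cut-off errors are $O(e^{-c/r_j^2})$, so
$$\iint\big(|\nabla W_j|^2+V_jW_j^2\big)\chi^2(r_jx)\,G\le C.$$
Hence, in similarity variables, $W$ is locally square integrable in time with values in the form domain of $\mathcal H_U$. Since $C_c^\infty(\{U>0\})$ is dense in that domain, $W$ is the unique variational solution with initial value $\varphi$.

Finally, $w^{j+1}(x)=e^\beta W_j(x/e,-e^{-2})$ is dominated by $Ce^{|x|^2/(4e^2)}\in L^2_\rho$, and it converges almost everywhere.

(ii) This follows from (i) by contradiction, using (iii) and the compactness of $S_U$.

(iii) Let $U^{(i)}\to U$ in $\mathcal K$ and $\varphi_i\rightharpoonup\varphi$. The corresponding semigroup solutions satisfy the same domination and energy bounds as $W_j$. The proof of (i) gives $S_{U^{(i)}}\varphi_i\to S_U\varphi$, which implies norm convergence. ∎

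By (iii), the third eigenvalue of $\mathcal H_U$ is continuous on the connected set $\mathcal K$. It is at least $\beta$ for planar cones and at most $a$ for the other cones. Dead-core points therefore fall into three classes:

- *ODE points*, where $\mathcal K=\{\bar u\}$;
- *planar points*, where all tangent flows are planar;
- *conical points*, where all tangent flows are cones with $k\ge2$.

If the first eigenvalue is at least $\mu$ throughout $\mathcal K$, with $\mu\le\beta$, then (ii) and (5.2) show that every Jacobi field satisfies
$$\sup_{Q_r}|w|\le C_\varepsilon r^{\mu-\varepsilon}\quad\text{for all }\varepsilon>0.\tag{5.3}$$

### 5.2. A dichotomy

Assume in this subsection that all elements of $\mathcal K$ agree up to orthogonal transformations. Let $\sigma\le\beta+1$ be larger than the first eigenvalue, and let $\mu$ be the largest eigenvalue below $\sigma$. Let $P_j$ be the spectral projection of $\mathcal H_{U_j}$ on $(-\infty,\sigma)$. Set
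$$y_j=\|P_jw^j\|,\qquad z_j=\|(I-P_j)w^j\|+r_jM_j,\qquad\lambda_-=e^{\beta-\sigma}<\lambda_+=e^{\beta-\mu}.$$
Self-similarity of tangent flows gives $U_{j+1}-U_j\to0$, hence $\|P_{j+1}-P_j\|\to0$. By Lemma 5.1(ii), for each $\eta>0$ we can choose $j_1,\varepsilon_1$ so that
$$y_{j+1}\ge\lambda_+y_j-\eta(y_j+z_j),\qquad z_{j+1}\le\lambda_-z_j+\eta(y_j+z_j)\tag{5.4}$$
whenever $j\ge j_1$ and $\|\tilde u^j-u^j\|\le\varepsilon_1$. Fix $\eta<(\lambda_+-\lambda_-)/4$. Under the same conditions,
$$y_j>z_j\quad\Longrightarrow\quad y_{j+1}>z_{j+1}\ \text{ and }\ y_{j+1}\ge\tfrac12(\lambda_++\lambda_-)\,y_j.\tag{5.5}$$

The following is a discrete form of the alternative in [FK, MZ].

**Lemma 5.2.** *Let $w$ solve (5.1), with $\|\tilde u^j-u^j\|\to0$. Then one of the following holds:*

*(A) $z_j=o(y_j)$ and $\liminf y_{j+1}/y_j\ge\lambda_+$;*

*(B) $y_j=o(z_j)$ and $[w]_j\le(\lambda_-+o(1))^j$.*

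*Proof.* Here (5.4) holds with $\eta=o(1)$. If $y_j>z_j$ for some large $j$, this persists by (5.5). Then
$$z_{j+1}/y_{j+1}\le(\lambda_-/\lambda_+)\,z_j/y_j+o(1),$$
which gives (A). Otherwise $y_j\le z_j$ for all large $j$. We may assume $z_j>0$, since otherwise $w$ eventually vanishes. By (5.4), $\vartheta=\limsup y_j/z_j$ satisfies $\vartheta\ge(\lambda_+/\lambda_-)\vartheta$. So $\vartheta=0$, and (B) follows. ∎

**Definition 5.3.** A Jacobi field is *tame* if $\sup_{Q_r}|w|=O(r^{\beta-\varepsilon})$ for all $\varepsilon>0$.

Tame fields form a vector space. By (5.2), they are exactly the Jacobi fields satisfying (B) for $\sigma=\beta$.

### 5.3. Uniqueness of the tangent flow up to rotation

**Proposition 5.4.** *If $n\le3$, all elements of $\mathcal K$ agree up to orthogonal transformations.*

*Proof.* We only need to consider conical points.

**Step 1.** *Cones with $k=2$.* The period of the positive nonconstant solutions of (4.3) is an analytic function of their energy. It tends to $2\pi/\sqrt{2\beta}<\pi$ at the constant solution. By Fatou's lemma, its lower limit at the limiting orbit $c_p|\cos\theta|^\beta$ is at least $\pi$. Thus it is not constant, and there are only countably many cones with $k=2$, up to rotation.

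If $\mathcal K$ contains only such cones, its image modulo $O(n)$ is a countable connected metric space, hence a point.

**Step 2.** *Cones with $k=n$.* Assume that some $U_*=r^\beta g_*(\theta)\in\mathcal K$ has $g_*>0$ on the sphere. We show that $\mathcal K=\{U_*\}$, by Simon's method [Si]. In this step, norms are those of $L^2(S^{n-1})$.

By compactness, the first eigenvalue is bounded below on $\mathcal K$ by a number larger than $\beta-2$. By (5.3), $|u_t|\le Cr^{\beta-2+\alpha}$ in $Q_r$ for some $\alpha>0$. Thus $g(s,\theta)=e^{\beta s}u(e^{-s}\theta,0)$ satisfies
$$g_{ss}-(2\beta+n-2)g_s-\mathcal E'(g)=F,\qquad|F|\le Ce^{-\alpha s},\tag{5.6}$$
where
$$\mathcal E(g)=\int_{S^{n-1}}\Big(\frac12|\nabla g|^2-\frac{\beta(\beta+n-2)}2g^2+\frac{g^{p+1}}{p+1}\Big).$$
Multiply (5.6) by $g_s$ and integrate up to times along which $u_{e^{-s}}\to U_*$. This gives
$$I(s):=\int_s^\infty\|g_s\|^2+e^{-\alpha s}\le C|\mathcal E(g(s))-\mathcal E(g_*)|+Ce^{-\alpha s}.$$

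The Łojasiewicz–Simon inequality [Si, Theorem 3] provides $\kappa\in(0,1/2]$ such that
$$|\mathcal E(g)-\mathcal E(g_*)|^{1-\kappa}\le C\|\mathcal E'(g)\|$$
in a $C^3$ neighborhood of $g_*$. By compactness and interior regularity, for large $s$ the function $g(s)$ lies in this neighborhood as soon as it is close to $g_*$ in $L^2$.

Suppose that this is the case on $[s,s+3]$. Differentiating (5.6) in $s$ and using Caccioppoli's inequality, we have
$$\int_{s+1}^{s+2}\|g_{ss}\|^2\le C\int_s^{s+3}\big(\|g_s\|^2+\|F\|^2\big).$$
Hence
$$I(s+3)^{2-2\kappa}\le C\int_{s+1}^{s+2}\|\mathcal E'(g)\|^2+Ce^{-\alpha s}\le C\big(I(s)-I(s+3)\big).$$
Treating separately the cases $I(s+3)\ge I(s)/2$ and $I(s+3)<I(s)/2$, we deduce
$$\int_s^{s+3}\|g_s\|\le C\big(I(s)-I(s+3)\big)^{1/2}\le C\big(I(s)^\kappa-I(s+3)^\kappa\big).$$
Start from a large $s$ at which $g(s)$ is very close to $g_*$, and sum these inequalities. Then $g$ never leaves the neighborhood and has finite length. So it converges, necessarily to $g_*$. ∎

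## 6. The upper bound at planar points

**Proposition 6.1.** *Let $n\ge1$ and $0<p<1$. At a planar point, (1.3) holds and $u(0,-\tau)\le C\tau^\beta$ for small $\tau>0$.*

*Proof.* **Step 1.** *There is a unit vector $\nu$ such that $u_e$ is tame for all $e\perp\nu$.*

Otherwise there is a plane $E\subset\mathbb R^n$ such that no $u_e$ with $e\in E\setminus\{0\}$ is tame. Take $\sigma=\beta$. By (5.5), the proof of Lemma 5.2 and compactness of the unit circle, $z_j/y_j\to0$ uniformly for these fields. So for large $j$, the map $e\mapsto P_j(u_e)^j$ sends $E$ onto the two-dimensional range of $P_j$.

Along a subsequence, $U_j\to\Pi_{\nu'}$ for some $\nu'$. We can thus choose $e_j\in E$, and then $\delta_j>0$ small, such that $w=u_{e_j}+\delta_ju_t$ satisfies $[w]_j\le C$ and $w^j\to|x\cdot\nu'|^a$. By Lemma 5.1, $W_j\to|x\cdot\nu'|^a$ locally uniformly off the plane $x\cdot\nu'=0$. The negative part of $W_j$ is subcaloric, locally bounded, and tends to zero almost everywhere. It therefore tends to zero uniformly in $Q_{1/2}$. Since $u_{r_j}\to c_p|x\cdot\nu'|^\beta$, we get
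$$c_pW_j-u_{r_j}\ge-o(1)\quad\text{in }Q_{1/2}.$$

We remove the error by an argument of Caffarelli [Ca]. Fix $(x',t')\in Q_{1/4}$ and let $\Gamma'=\Gamma(\cdot-x',\cdot-t')$. Let $L$ now be the linearization at $u_{r_j}$. By concavity,
$$L(\Gamma'-u_{r_j})\ge-\Gamma'^{\,p}+u_{r_j}^p+pu_{r_j}^{p-1}(\Gamma'-u_{r_j})\ge0.$$
Moreover, $\Gamma'\ge\gamma4^{-\beta}$ on the parabolic boundary of $Q_{1/4}(x',t')$. For large $j$, the maximum principle applied to $c_pW_j-u_{r_j}+\Gamma'$ gives $c_pW_j(x',t')\ge u_{r_j}(x',t')>0$.

So $u$ increases in the direction $(e_j,\delta_j)$ in $Q_{r_j/4}$. Hence $u(-se_j,-s\delta_j)\le u(0,0)=0$ for small $s>0$. This contradicts $u>0$ for $t<0$.

**Step 2.** *A one-sided estimate with a power gain.* Write $x_1=x\cdot\nu$. By Step 1, all tangent flows are invariant along $\nu^\perp$. Thus $\mathcal K=\{\Pi_\nu\}$, which is (1.3).

In $Q_r$ we have $|u_e|\le Cr^{\beta-1/2}$ for unit vectors $e\perp\nu$. By (5.3) with $\mu=a$, we also have $|u_t|\le Cr^{\beta-3/2}$. Hence
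$$u(x,t)\le u(x_1\nu,0)+Cr^{\beta+1/2}\quad\text{in }Q_r.$$
The sharp constant in (3.1) gives $v(x_1\nu,0)\le|x_1|+Cx_1^2$. With $\alpha=1/(2\beta)$, we obtain
$$v\le|x_1|+C_0(|x|^2-t)^{(1+\alpha)/2}\quad\text{near the origin}.\tag{6.1}$$

**Step 3.** *A barrier.* For small $\ell>0$, set
$$R=(|x|^2-t+\ell^2)^{1/2},\qquad D=\ell+C_0R^{1+\alpha},\qquad s=|x_1|+D,$$
$$\psi(x_1,D)=s^a+\frac a{a-1}D^{2a-1}s^{1-a},\qquad L_0=\partial_t-\Delta+\frac{a(a-1)}{s^2}.$$
As a function of the two variables $(x_1,D)$, $\psi$ satisfies $\psi_{x_1}(0,D)=0$ and $\psi_{x_1x_1}=a(a-1)s^{-2}\psi$. It is of class $C^2$, and
$$|\psi_D|\le Cs^{a-1},\qquad|\psi_{x_1D}|\le Cs^{a-2},\qquad|\psi_{DD}|\le Cs^{a-1}/D.$$
We also have $s\le CR$ and
$$|D_t|+|\Delta D|\le CR^{\alpha-1},\qquad|D_{x_1}|\le CsR^{\alpha-1},\qquad|\nabla D|^2\le CDR^{\alpha-1}.$$
Consequently,
$$|L_0\psi|\le Cs^{a-1}R^{\alpha-1}\le Cs^{a+\alpha-2}.$$

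Since $s_t\le0$, $|\nabla s|\ge1$ and $\Delta s\ge0$ in distributions, we have $L_0(s^{a+\alpha/2})\le-cs^{a+\alpha/2-2}$. Set $\Psi=\psi-s^{a+\alpha/2}$. Then there are $r_*,C_1>0$ such that, for all $\ell\le r_*$,
$$L_0\Psi\ge0,\qquad\tfrac12s^a\le\Psi\le C_1s^a\quad\text{in }Q_{r_*}.$$

Let $\hat u=u+c_p\ell\Psi/C_1$. By (6.1),
$$\hat u\le c_p(s-\ell)^\beta+c_p\ell s^a\le c_ps^\beta.$$
Hence $\hat u^p-u^p\ge p\hat u^{p-1}(\hat u-u)\ge a(a-1)s^{-2}(\hat u-u)$, and $\hat u$ is a supersolution of the equation.

On the parabolic boundary of $Q_{r_*}$ we have $\hat u-u\ge c\ell$, while $u(x,t-\tau)-u(x,t)\le C\tau$. Take $\ell=C_2\tau$ with $C_2$ large. By comparison,
$$u(0,-\tau)\le\hat u(0,0)\le C\ell^\beta.\qquad∎$$

## 7. ODE points are degenerate

**Proposition 7.1.** *Let $n\ge1$ and $0<p<1$. At an ODE point, every spatial derivative $u_e$ is tame.*

*Proof.* Apply Lemma 5.2 to $w=u-\bar u$, with $\tilde u=\bar u$ and $\sigma=\beta+1$. In case (B), we have $\sup_{Q_r}|w|=O(r^{\beta+1-\varepsilon})$ for all $\varepsilon>0$. Since $|u_e|=|w_e|$ is subcaloric, Caccioppoli's inequality for (5.1) gives
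$$\sup_{Q_{r/4}}|u_e|\le Cr^{-1}\sup_{Q_r}|w|,$$
and the conclusion follows. It remains to exclude case (A).

In that case $\varepsilon_j:=\|w^j\|\sim[w]_j$ and $\liminf\varepsilon_{j+1}/\varepsilon_j\ge1$. So $\varepsilon_j\ge r_j$ for large $j$. Since $\varepsilon_j\to0$, alternative (B) holds for $\sigma=\beta$. Thus $w^j/\varepsilon_j$ approaches the space of Hermite polynomials of degree two. By Lemma 5.1, along a subsequence,
$$\frac{u_{r_j}-\bar u}{\varepsilon_j}\to\bar u^{\,p}\,\Theta,\qquad\Theta=Ax\cdot x+2t\operatorname{tr}A,\tag{7.1}$$
for some symmetric matrix $A\ne0$. The convergence is locally smooth for $-1<t<0$. By (5.2), the left side is bounded by $Ce^{|x|^2/4}$ for $t\ge-1/2$.

**Step 1.** *We have $A\ge0$.* The function $\zeta_j=u_{r_j}^{1-p}/(1-p)$ solves
$$\zeta_t-\Delta\zeta=\frac p{1-p}\frac{|\nabla\zeta|^2}\zeta-1.\tag{7.2}$$
Let $\tau=1/\beta$ and
$$\psi_j=\Big(\frac{\zeta_j(\cdot,-\tau)-\tau}{\varepsilon_j}+1\Big)_+^{\beta/2}\mathbf 1_{\{|x|<d/r_j\}},\qquad\Psi_j=e^{(t+\tau)\Delta}\psi_j+b_j.$$
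By concavity of $u\mapsto u^{1-p}$, we have $\psi_j\le Ce^{\beta|x|^2/8}$. By (7.1), $\psi_j\to\psi=(\Theta(\cdot,-\tau)+1)_+^{\beta/2}$ locally uniformly. Hence $\Psi_j\to e^{(t+\tau)\Delta}\psi$ locally uniformly in $\mathbb R^n\times[-\tau,0]$.

We use a comparison function of a type familiar in extinction problems (cf. [HV]). The function $f=\varepsilon_j\Psi_j^{1-p}$ satisfies $f_t-\Delta f=\frac p{1-p}|\nabla f|^2/f$. Therefore $(-t-\varepsilon_j)_++f$ is a supersolution of (7.2). It lies above $\zeta_j$ at $t=-\tau$, and also on $|x|=d/r_j$ because $\varepsilon_j\ge r_j$. By comparison,
$$u_{r_j}\le\varepsilon_j^{\beta/2}\Psi_j\quad\text{for }-\varepsilon_j\le t<0.$$

Suppose that $Ae\cdot e<0$ for some unit vector $e$. For large $R$, the function $\psi$ vanishes on $B_{cR}(Re)$, and it has polynomial growth. Given $\delta>0$, we can thus fix $R$ such that $\Psi_j\le\delta$ on $B_1(Re)\times[-\tau,0]$ for large $j$. For small $\delta$, this contradicts (2.3) at the point $(Re,-\varepsilon_j/2)$, with radius $(\varepsilon_j/2)^{1/2}$.

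**Step 2.** *We have $\operatorname{tr}A\le0$.* Suppose that $c:=\operatorname{tr}A>0$. We first note that
$$|\Delta u_{r_j}(x,-e^{-2})|\le C\varepsilon_j(1+|x|)^\beta e^{|x|^2/3}.\tag{7.3}$$
Indeed, if $\varepsilon_je^{|x|^2/3}$ is below a small constant, then $|u_{r_j}-\bar u|\le\bar u/2$ on $B_1(x)\times[-1/2,-e^{-2}]$, and (7.3) follows from interior estimates. At the other points it follows from (2.2).

Let $\phi$ be the Jacobi field in $B_d\times[-r_{j+1}^2,0)$ which equals $\Delta u+c\varepsilon_ju_t$ on the parabolic boundary. Then $|\phi|\le C$ and, by (2.1),
$$\phi\le\Delta u+c\varepsilon_ju_t.\tag{7.4}$$
By (7.1), (7.3) and dominated convergence,
$$\varepsilon_j^{-1}r_{j+1}^2\,\phi^{j+1}\to c\,\bar u(-1)^p>0\quad\text{in }L^2_\rho.$$

Take $\sigma=\beta-1$, so that $P_i$ is the projection onto constants. Fix a large $j$ in the subsequence. Then $\phi$ satisfies $y_{j+1}>z_{j+1}$, and $\phi^{j+1}$ has positive mean. By (5.5) and Lemma 5.1(ii), both properties persist. Hence $\int\phi^i\rho>0$ for all $i>j$.

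On the other hand, as $i\to\infty$,
$$r_i^2(\Delta u+c\varepsilon_ju_t)^i\to-c\varepsilon_j\bar u(-1)^p<0\quad\text{in }L^2_\rho.$$
This contradicts (7.4).

Steps 1 and 2 give $A=0$, so case (A) cannot occur. ∎

## 8. Generic dead-core points are planar: proof of Theorem 1.1(ii)

By Theorem 1.1(i) and Proposition 6.1, it suffices to show that, for almost every $\xi$, all dead-core points are planar.

A *tangent direction* to a set $\mathcal B$ at $\omega$ is a limit of $(\tilde\omega-\omega)/|\tilde\omega-\omega|$ with $\tilde\omega\in\mathcal B$ and $\tilde\omega\to\omega$.

**Lemma 8.1.** *Let $\mathcal B\subset\mathbb R^m\times\mathbb R^{n+1}$, and let $\pi$ be the projection onto $\mathbb R^m$. Assume that, at each point of $\mathcal B$, the tangent directions lie in a subspace $F$ with $\dim F\le m$ and $\pi(F)\ne\mathbb R^m$. Then $\pi(\mathcal B)$ is Lebesgue null.*

*Proof.* By the cone criterion [Fe, 3.3.5], $\mathcal B$ is covered by countably many Lipschitz images $f(\mathbb R^m)$. Almost every point of $f^{-1}(\mathcal B)$ is a point of differentiability of $f$ and of outer density one. At such a point, the range of $Df$ lies in the corresponding subspace $F$. So the Jacobian of $\pi\circ f$ vanishes there, and the area formula concludes the proof. ∎

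Let $\Sigma$ be the set of triples $\omega=(\xi,x_0,T)$ such that $T=T(u_0^\xi)<\infty$ and $x_0$ is a dead-core point. For $\omega\in\Sigma$, let $u$ be the translated solution. Let $w_i$ be its Jacobi field with initial value $\phi_i$ and zero boundary values, so that $w_i$ is the derivative of the solution with respect to $\xi_i$.

By Proposition 5.4, Section 5.2 applies at every $\omega$. We take $\sigma=\beta$ and denote by $N$ the common index of the tangent flows.

**Step 1.** *There is an $N$-dimensional space of finite combinations of the $w_i$ which contains no nonzero tame field.*

At any fixed time between the initial time and the dead-core time, the $w_i$ span a dense subspace of $C_0(\Omega)$. Indeed, a measure annihilating them generates a solution of the adjoint equation which vanishes at the initial time. The potential is bounded on this time interval. By backward uniqueness [LM], the adjoint solution vanishes identically, and so does the measure.

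Let $E_j\subset C_c^\infty(\mathbb R^n)$ be an $N$-dimensional space on which $\|P_j\varphi\|\ge2\|(I-P_j)\varphi\|$. We may take all $E_j$ to be rotations of a single space. For $\varphi\in E_j\setminus\{0\}$, consider the Jacobi field with zero boundary values which equals $r_j^\beta\varphi(x/r_j)$ at time $-r_j^2$. It satisfies $w^j=\varphi$ and $M_j\le Cr_j^\beta\|\varphi\|$. Hence $y_j>z_j$ if $j$ is large.

Fix such a $j\ge j_1$. By density and the maximum principle, the inequality $y_j>z_j$ also holds for all nonzero elements of some $N$-dimensional space of finite combinations of the $w_i$. By (5.5), none of them is tame.

**Step 2.** *Tangent directions give tame fields.*

For rational $d,\varepsilon>0$ and an integer $J$ with $r_J<d$, let $\Sigma(d,\varepsilon,J)$ be the set of $\omega\in\Sigma$ such that $\operatorname{dist}(x_0,\partial\Omega)>2d$, $T>4d^2$ and
$$\|u^{j+1}-u^j\|\le\varepsilon\quad\text{for all }j\ge J.\tag{8.1}$$
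For small $d$ and any $\varepsilon$, each $\omega\in\Sigma$ belongs to this set when $J$ is large. This follows from the self-similarity of tangent flows.

Fix $m$ and the coordinates $(\xi_i)_{i>m}$, and regard $\Sigma(d,\varepsilon,J)$ as a subset of $\mathbb R^m\times\mathbb R^{n+1}$. We claim that there is $\varepsilon(\omega,d)>0$ with the following property. If $\varepsilon\le\varepsilon(\omega,d)$, $\omega\in\Sigma(d,\varepsilon,J)$, and $(\dot\xi,\dot x,\dot T)$ is a tangent direction to this set at $\omega$, then
$$w=\sum_{i\le m}\dot\xi_iw_i+\dot x\cdot\nabla u+\dot T\,u_t\quad\text{is tame.}\tag{8.2}$$

Let $\tilde\omega\to\omega$ realize this direction. Let $\tilde u$ be the corresponding translated solutions, and put $D=\tilde u-u$. By the contraction property and the Lipschitz continuity of $u$, we have $|D|\le C|\tilde\omega-\omega|$ in $Q_d$. Moreover, $D/|\tilde\omega-\omega|\to w$ uniformly in $B_d$ at each negative time.

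Write $\frac12(\lambda_++\lambda_-)=1+c$ with $c>0$. Increase $j_1$ so that $\|P_{i+1}-P_i\|\le c/4$ for $i\ge j_1$. Choose $\varepsilon(\omega,d)$ so that
$$(2+8/c)\,\varepsilon(\omega,d)\le\varepsilon_1.$$

Suppose that $w$ is not tame. Then $y_j(w)\to\infty$ and $z_j(w)=o(y_j(w))$. We may thus fix $j\ge\max(J,j_1)$, and then $\tilde\omega$ close to $\omega$, such that
$$y_i(D)>z_i(D),\qquad\|D^i\|\le\varepsilon_1\tag{8.3}$$
holds for $i=j$.

Assume (8.3) for some $i\ge j$. Then $\|D^i\|\le2y_i(D)$. By (8.1), $\|D^{i+1}-D^i\|\le2\varepsilon$. Together with (5.5), this gives
$$(1+c)\,y_i(D)\le y_{i+1}(D)\le(1+c/2)\,y_i(D)+2\varepsilon.$$
So $y_i(D)\le4\varepsilon/c$ and $\|D^{i+1}\|\le8\varepsilon/c+2\varepsilon\le\varepsilon_1$. Thus (8.3) holds for $i+1$.

By induction, $y_i(D)$ both grows exponentially and stays bounded. This contradiction proves (8.2).

**Step 3.** *Dimension count.*

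Put $N_*=n+1$ at ODE points and $N_*=n+2$ at conical points. By Proposition 4.3 and $n\le3$, we have $N\ge N_*$.

Let $\mathcal B_m$ be the set of nonplanar $\omega\in\Sigma$ for which the coefficients of the tame combinations of $w_1,\dots,w_m$ form a subspace of codimension at least $N_*$ in $\mathbb R^m$. By Step 1, every nonplanar $\omega$ lies in some $\mathcal B_m$.

The set $\mathcal B_m$ is Borel. Indeed, $T$ is lower semicontinuous, and the type of a point is determined by the limits of $u^j$. By (5.5) and Lemma 5.2, the codimension condition says that the $N_*$-th singular value of the map $\dot\xi\mapsto\sum_{i\le m}\dot\xi_iw_i^j$ grows exponentially in $j$. The projection of $\mathcal B_m$ on the $\xi$ variable is thus analytic, hence measurable.

For $\omega\in\mathcal B_m$, let $F$ be the space of all $(\dot\xi,\dot x,\dot T)$ satisfying (8.2). Then
$$\dim F\le m+n+1-N_*.$$
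At a conical point, $\dim F\le m-1$. At an ODE point, $\dim F\le m$, and $F$ contains $\{0\}\times\mathbb R^n\times\{0\}$ by Proposition 7.1. In both cases $\pi(F)\ne\mathbb R^m$.

For fixed $(\xi_i)_{i>m}$, the set $\mathcal B_m$ is the countable union of the sets
$$\{\omega\in\mathcal B_m\cap\Sigma(d,\varepsilon,J):\ \varepsilon\le\varepsilon(\omega,d)\}.$$
By Step 2 and Lemma 8.1, each of them has null projection on $\mathbb R^m$. By Fubini's theorem, the set of $\xi$ admitting a nonplanar dead-core point is null. ∎

## 9. Ellipsoids: proof of Theorem 1.3

Here Proposition 5.4 is not available in all dimensions. We use the following property of positive Jacobi fields instead.

**Lemma 9.1.** *Let $\mathcal C$ be an open convex cone. Assume that each $U\in\mathcal K$ is positive in $\mathcal C$, and that $\mathcal Q_U(\varphi)<\beta\|\varphi\|^2$ for some $\varphi\in C_c^\infty(\mathcal C)$, depending on $U$. Then no Jacobi field which is positive for $x\in\mathcal C$ is tame.*

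*Proof.* By compactness of $\mathcal K$, we may choose the functions $\varphi$ with support in a fixed compact set $\mathcal C'\subset\mathcal C$, and with $\|\varphi\|=1$ and $\mathcal Q_U(\varphi)\le\beta-2c$ for a fixed $c>0$.

Let $w$ be such a field. The function $\omega(y,s)=e^{\beta s}w(e^{-s}y,-e^{-2s})$ solves $\omega_s=(\beta-\mathcal H_s)\omega$, where $\mathcal H_s$ is formed with $u_{e^{-s}}(\cdot,-1)$. Fix $\ell>0$. For large $s$, these rescalings stay close to a single $U\in\mathcal K$ on $[s,s+\ell]$. On this interval, Picone's inequality gives
$$\frac d{ds}\int\varphi^2\log\omega\;\rho\ge c.$$
By the parabolic Harnack inequality, with $C$ independent of $\ell$,
$$\min_{\mathcal C'}\omega(\cdot,s+\ell+1)\ge C^{-1}\max_{\mathcal C'}\omega(\cdot,s+\ell)\ge C^{-1}e^{c\ell}\min_{\mathcal C'}\omega(\cdot,s).$$
For large $\ell$, this forces exponential growth of $\omega$. ∎

*Proof of Theorem 1.3.* The solution is time-decreasing and even in each variable. By Hopf's lemma, $\nabla u$ is a positive multiple of $(x_i/l_i^2)_i$ on $\partial\Omega$ for $t>0$.

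The functions $u_i=u_{x_i}$ and $R_{ij}=x_ju_i-x_iu_j$ are Jacobi fields which vanish initially. The maximum principle gives
$$u_i>0\ \text{ for }x_i>0,\qquad R_{ij}\ge0\ \text{ for }x_i,x_j>0,\ i<j.\tag{9.1}$$
Since $l_1<l_2$, we also have $R_{12}>0$ in $\mathcal C=\{x_1>0,\ x_2>0\}$. In particular, $0$ is a dead-core point. By Theorem 1.2 and Proposition 6.1, it suffices to show that it is planar.

Suppose that it is an ODE point. The function $(x_1)_+$ has Rayleigh quotient $\beta-1$ for $\mathcal Q_{\bar u}$. Lemma 9.1, applied in $\{x_1>0\}$, shows that $u_1$ is not tame. This contradicts Proposition 7.1.

Suppose that it is a conical point, and let $U\in\mathcal K$. In what follows, subscripts on $U$ denote partial derivatives. If $U_2\equiv0$, then (9.1) gives $U_j\equiv0$ for all $j\ge2$, and $U$ is planar. So $U_2\not\equiv0$, and then $U_1\not\equiv0$ by (9.1).

The subspace $\{U=0\}$ is invariant under the coordinate reflections, and it contains neither of the first two coordinate axes. It therefore lies in $\{x_1=x_2=0\}$. By the strong maximum principle, $U$, $U_1$ and $U_2$ are positive in $\mathcal C$.

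The function $U_{12}$ vanishes on $\partial\mathcal C$, and $\mathcal JU_{12}<0$ in $\mathcal C$ by (4.2). Lemma 4.1, applied to $(-U_{12})_+\mathbf 1_{\mathcal C}$, shows that $U_{12}\ge0$ in $\mathcal C$. Also $U_{12}\not\equiv0$ there. As in (4.5), the function $\varphi=x_1U_2\mathbf 1_{\mathcal C}$ satisfies
$$\mathcal Q_U(\varphi)-\beta\|\varphi\|^2=-4\int_{\mathcal C}x_1U_2U_{12}\,\rho<0.$$
It can be approximated in the form norm by functions in $C_c^\infty(\mathcal C)$. By Lemma 9.1, $R_{12}$ is not tame.

However, (3.1) gives $|R_{12}|\le Cr^\beta$ in $Q_r$. This contradiction shows that $0$ is a planar point. ∎
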